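\documentclass[leqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{prop}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\Met}{\operatorname{Met}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}
\title[$L^2$ harmonic theory and the fibres of the period map]{$L^2$ harmonic theory, smooth structures and the fibres of the period map}
\author{Claude}
\date{Autonomous unpublished manuscript}

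\begin{abstract}
We prove an $h$-principle for the period map, which sends a Riemannian metric on a $4$-manifold to its space of self-dual harmonic $2$-forms. On every closed oriented $4$-manifold, the metrics with period in a given open set have the weak homotopy type of that set, and the metrics which make a given class of positive square self-dual form a weakly contractible space. Away from its critical points, of which there are none if $b^+\le 3$, the period map is a fibration with weakly contractible fibres. The $h$-principle holds in all even dimensions above two, and on complete open manifolds with finite-dimensional middle $L^2$ harmonic space. We also disprove a conjecture of Kato, according to which self-dual $L^2$ harmonic forms distinguish two homeomorphic open $4$-manifolds.
\end{abstract}

\maketitle

\section{Introduction}

Gauge theory separates smooth structures by non-linear equations whose linear part is the theory of harmonic $2$-forms. One would like to know whether this linear part remembers the smooth structure by itself. On a closed $4$-manifold the dimension of the space of self-dual harmonic forms is topological, but its position in cohomology, the \emph{period}, moves with the metric. The homotopy type of the set of metrics with a given period is a priori a smooth invariant. On an open manifold even the dimension depends on the metric.

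Kato \cite{kato} proposed a concrete way in which the smooth structure should appear. Following him, call a form \emph{$L^2$ exact at infinity} if it has a square integrable primitive outside a compact set. Let $\cH^+_e(X,g)$ be the space of self-dual $L^2$ harmonic forms with this property. He considers an open subset $X_K$ of the $K3$ surface which is homeomorphic to $\#^3(S^2\times S^2)\setminus\mathrm{pt}$. He shows that $X_K$ has no complete quasi-cylindrical metric of positive scalar curvature with $\cH^+_e\neq0$, although the standard smoothing has one. He conjectures that $\cH^+_e(X_K,g)=0$ for every complete metric $g$.

On closed manifolds the derivative of the period map is classical \cite{donaldson,dk}. Surjectivity of the map is conjectured in \cite{katz}. Gay and Kirby \cite{gk} made any integral class of positive square self-dual. Scaduto \cite{scaduto} proved that the image is always dense, and that the map is onto if $b^+=1$. These results concern the image. Our subject is the topology of the fibres, for which we know of no earlier general result, even on connectedness.

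Let $(X,g_0)$ be a connected oriented complete Riemannian manifold without boundary, compact or not, of dimension $n=2m$. Let $Z$ be the space of closed $L^2$ forms of degree $m$, and $\cB$ the closure of $d\Omega_c^{m-1}(X)$ in $Z$. The reduced $L^2$ cohomology $H=Z/\cB$ carries the pairing $Q(u,v)=\int_Xu\wedge v$. We assume $\dim H<\infty$. Let $\cS$ be the set of inner products on $H$ of the form
\[
G(v,w)=Q(v,Jw),\qquad J^2=(-1)^m .
\]
For even $m$, the map $G\mapsto\ker(J-1)$ identifies $\cS$ with the Grassmannian of maximal positive subspaces of $H$. For odd $m$, it is the Siegel space.

Let $\Met=\Met(X,g_0)$ be the space of smooth metrics equal to $g_0$ outside a compact set, with the direct limit of the $C^\infty$ topologies. If $X$ is closed, this is the space of all metrics. For $g\in\Met$, the space $\cH(X,g)$ of $L^2$ harmonic $m$-forms is isomorphic to $H$ and is preserved by the Hodge star. Its $L^2$ inner product defines the \emph{period map}
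\[
\Pi:\Met\longrightarrow\cS .
\]

\begin{definition}
For a submanifold $\Sigma\subset\cS$, let $\Met_\Sigma$ be the set of $g\in\Pi^{-1}(\Sigma)$ at which $\Pi$ is transverse to $\Sigma$. A metric is regular if $d\Pi_g$ is onto. The set of regular metrics is denoted by $\Met^{\rm reg}$.
\end{definition}

\begin{theorem}\label{main}
Suppose $n\ge4$ and $\dim H<\infty$.

$(1)$ For every submanifold $\Sigma\subset\cS$, the map $\Pi:\Met_\Sigma\to\Sigma$ is a weak homotopy equivalence.

$(2)$ $\Met^{\rm reg}$ is open and dense, and $\Pi:\Met^{\rm reg}\to\cS$ is a Serre fibration with weakly contractible fibres.
\end{theorem}

Weak contractibility includes non-emptiness, which is the short part of the proof. In dimension four the transversality condition is often automatic. Write $b^\pm$ for the indices of $Q$.

\begin{corollary}\label{four}
Suppose $n=4$ and $\dim H<\infty$.

$(1)$ For every open $U\subset\cS$, the map $\Pi^{-1}(U)\to U$ is a weak homotopy equivalence.

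$(2)$ Let $V\subset H$ be a positive (negative) definite subspace with $\dim V\le3$. The space of all metrics for which $V$ is self-dual (anti-self-dual) is weakly contractible.

$(3)$ If $\min(b^+,b^-)\le3$, then $\Pi:\Met\to\cS$ is a Serre fibration with weakly contractible fibres.

$(4)$ Consider a bundle of closed connected oriented smooth $4$-manifolds over a CW complex. Every maximal positive subbundle of its second cohomology bundle is the bundle of self-dual harmonic forms of a continuous family of fibrewise metrics.
\end{corollary}

Part $(3)$ applies, for instance, to every smooth structure on the $K3$ surface. When $b^+=1$, part $(1)$ shows that two metrics with periods in the same chamber are joined by a path which meets no wall. This gives a direct reason why Donaldson invariants depend only on the chamber, a fact which Kotschick and Morgan \cite{km} proved by analysing wall crossing.

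For open manifolds we can also choose $g_0$ so that $H$ is topological. Put
\[
\hat H=\operatorname{Im}\bigl(H^m_c(X;\R)\to H^m(X;\R)\bigr).
\]

\begin{theorem}\label{open}
Let $X$ be a connected oriented open manifold of dimension $2m\ge4$ with $\dim\hat H<\infty$. There is a complete metric $g_0$ such that the following hold for all $g\in\Met(X,g_0)$.

$(1)$ The de Rham class gives an isomorphism $\cH(X,g)\cong\hat H$ which preserves the intersection forms.

$(2)$ Every element of $\cH(X,g)$ is $L^2$ exact at infinity.
\end{theorem}

No smooth product or periodic structure is assumed at the ends.

\begin{corollary}\label{conj}
Let $X$ be as in Theorem \ref{open}, of dimension four. Every maximal positive subspace of $\hat H$ is $\cH^+_e(X,g)$ for some complete $g$, and no complete metric gives a larger dimension. In particular $X_K$ has a complete metric with $\dim\cH^+_e=3$, so Kato's conjecture is false.
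\end{corollary}

\begin{remark}
Theorem \ref{main} fails for $n=2$, where the periods fill only the Jacobian locus. In dimension four, critical points of $\Pi$ can occur when $b^\pm\ge4$ (Remark \ref{critical}). For a fibre containing such a point, we determine the weak homotopy type of its regular part only.
\end{remark}

Here is the idea of the proof of Theorem \ref{main}. The period is close to $G$ as soon as the classes in $H$ have closed representatives whose energy is hardly larger than $G$. A region contributes no energy if the metric and the forms on it are pulled back from a complex of dimension $n-1$. This lets us concentrate the energy on many small cubes carrying constant forms. These forms can then be exchanged freely, subject to a single conservation law: the total of the matrices $\int\omega\wedge\omega$ is fixed.

A sphere of metrics can always be contracted linearly, but its periods are lost on the way. So we colour the cubes with $N$ colours, each colour being a sample of the whole manifold with weight $1/N$. The exchange makes the colours independent of one another. We then contract one colour at a time, and the energy changes by $O(1/N)$ only. A uniform implicit function theorem removes this error.

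The use of degenerate maps together with the Hurewicz theorem comes from the work of White on mapping area \cite{white} and of Babenko on systolic invariants \cite{babenko}. Reaching a convex hull by fine mixing is the idea behind convex integration \cite{gromov}. The model for Theorem \ref{open} is the case of cylindrical ends \cite{aps}.

\section{$L^2$ harmonic forms}

In Sections 2--4, $(X,g_0)$ is as in Theorem \ref{main}, and $b=\dim H$. We may assume that $\cS$ is not a point, because $\Met$ is convex.

\subsection{Energy and its variation}
Fix a basis of $H$. Then $\cS$ lies in the Euclidean space $\Sym$ of symmetric $b\times b$ matrices. If the basis is orthonormal for $G\in\cS$, the corresponding $J$ is orthogonal and $Q=J^{-1}$. A positive matrix $A$ then belongs to $\cS$ exactly when $J^{-1}AJ=A^{-1}$. Thus $\cS$ is the submanifold
\[
\{e^T: T\in\Sym,\ TJ=-JT\}.
\]
The spectrum of each such matrix is invariant under inversion, so
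\begin{equation}\label{dual}
G'\le\lambda G\ \Longrightarrow\ G'\ge\lambda^{-1}G\qquad(G,G'\in\cS).
\end{equation}

A \emph{frame} is a tuple $\omega=(\omega_1,\dots,\omega_b)\in Z^b$ representing the chosen basis. Its energy is the matrix
\[
E(g,\omega)_{ij}=\int_X\langle\omega_i,\omega_j\rangle_g\vol_g .
\]
If $\omega^g$ denotes the harmonic frame, then
\begin{equation}\label{pyth}
E(g,\omega)=\Pi(g)+E(g,\omega-\omega^g).
\end{equation}
For $T\in\Sym$, define a symmetric $2$-tensor $S_T=S_T(g,\omega)$ pointwise by
\[
\frac d{dt}\Big|_{t=0}\sum_{i,j}T_{ij}\langle\omega_i,\omega_j\rangle_{g+tk}\vol_{g+tk}=\langle S_T,k\rangle_g\vol_g ,
\]
and put
\[
\kappa(g,\omega)(T)=\int_X|S_T|_g\vol_g,\qquad \kappa_g=\kappa(g,\omega^g).
\]
These are seminorms on $\Sym$, which we regard as functions on its unit sphere $\mathbb S$. We collect both integrals in
\[
I(g,\omega)=\bigl(E(g,\omega),\kappa(g,\omega)\bigr)\in\Sym\times C(\mathbb S),
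\]
and write $I_U$ when they are taken over $U\subset X$. The tensor $S_T$ is quadratic in $\omega$ with universal coefficients. Hence, with norms in $L^2(g)$ and $C=C(n,b)$,
\begin{equation}\label{lip}
|I_U(g,\omega)-I_U(g,\omega')|\le C\|\omega-\omega'\|\,(\|\omega\|+\|\omega'\|).
\end{equation}

\begin{lemma}\label{near}
Let $G\in\cS$ and $0<\epsilon\le1$. If $E(g,\omega)\le(1+\epsilon)G$, then
\[
|\Pi(g)-G|\le C\epsilon,\qquad |\kappa_g-\kappa(g,\omega)|\le C\sqrt\epsilon ,
\]
where $C$ depends only on $n$, $b$ and an upper bound for $|G|$.
\end{lemma}

\begin{proof}
By \eqref{dual} and \eqref{pyth} we have $(1+\epsilon)^{-1}G\le\Pi(g)\le(1+\epsilon)G$, and therefore $E(g,\omega-\omega^g)\le2\epsilon G$. Now apply \eqref{lip}.
\end{proof}

For a smooth compactly supported symmetric $2$-tensor $k$, put $\|k\|=\sup|k|_g$.

\begin{lemma}\label{variation}
On $\{\|k\|\le\frac12\}$, both $\Pi(g+k)$ and $\omega^{g+k}\in L^2$ are real analytic in $k$ for this norm. The first two derivatives of $\Pi(g+k)$ are bounded by $C(n,b)|\Pi(g)|$, and
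\[
\langle d\Pi_g(k),T\rangle=\int_X\langle S_T(g,\omega^g),k\rangle_g\vol_g .
\]
\end{lemma}

\begin{proof}
Write $\langle u,v\rangle_{g+k}\vol_{g+k}=\langle Au,v\rangle_g\vol_g$. In an orthonormal coframe, $A$ is a universal analytic function of $k$, and it is uniformly positive. Let $A_{ij}$ be the blocks of the resulting quadratic form on $Z=\cH(X,g)\oplus\cB$. Minimising over $\cB$ gives
\[
\omega^{g+k}=\omega^g-A_{22}^{-1}A_{21}\omega^g,\qquad
\Pi(g+k)=A_{11}-A_{12}A_{22}^{-1}A_{21}.
\]
All assertions follow, since $A_{12}=A_{21}=0$ at $k=0$.
\end{proof}

For $G\in\Sigma$, let $\nu_G$ be the orthogonal complement of $T_G\Sigma$ in $T_G\cS\subset\Sym$. By Lemma \ref{variation}, a metric $g$ with period $G$ belongs to $\Met_\Sigma$ exactly when $\kappa_g>0$ on $\nu_G\cap\mathbb S$. Also $\kappa_g$ is continuous in $g$, so $\Met^{\rm reg}$ is open.

\subsection{Correction of periods}
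It is essential in the next lemma that $\delta_0$ does not depend on the geometry of the metrics $g_\sigma$.

\begin{lemma}\label{correct}
Let $P$ be a closed disc, $G:P\to\Sigma$ a continuous map, and $\kappa_0>0$. There are $\delta_0,C>0$ with the following property. Suppose $g:P\to\Met$ is continuous and
\[
|\Pi(g_\sigma)-G_\sigma|\le\delta\le\delta_0,\qquad
\kappa_{g_\sigma}\ge\kappa_0\ \text{ on }\nu_{G_\sigma}\cap\mathbb S .
\]
Then there is a continuous $g':P\to\Met_\Sigma$ such that $|\Pi(g'_\sigma)-G_\sigma|\le C\delta$, and $g'_\sigma=g_\sigma$ wherever $\Pi(g_\sigma)=G_\sigma$.
\end{lemma}

\begin{proof}
All constants below depend only on $n,b,\Sigma,G$ and $\kappa_0$. Write $\nu_\sigma=\nu_{G_\sigma}$, and let $p_\sigma$ be the orthogonal projection onto it. Near $G_\sigma$, the submanifold $\Sigma$ is a graph over its tangent space. So it is cut out of $\cS$ by a $\nu_\sigma$-valued function $\phi_\sigma$ whose derivative at $G_\sigma$ is $p_\sigma$. These functions are defined on balls of fixed radius in $\Sym$, are uniformly bounded in $C^2$, and are continuous in $\sigma$.

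The image of $\{\|k\|<1\}$ under $p_\sigma d\Pi_{g_\sigma}$ is convex with support function $\kappa_{g_\sigma}$. It therefore contains the open ball of radius $\kappa_0$ in $\nu_\sigma$. Lift an orthonormal basis for each $\sigma$, and patch the lifts by a fine partition of unity on $P$. We obtain a continuous family of linear maps $R_\sigma$ from $\nu_\sigma$ to a finite-dimensional space of smooth compactly supported tensors, with
\[
\|R_\sigma\|\le C,\qquad \|p_\sigma d\Pi_{g_\sigma}R_\sigma-1\|\le\tfrac14 .
\]

Put $\Phi_\sigma(t)=\phi_\sigma(\Pi(g_\sigma+R_\sigma t))$. By Lemma \ref{variation}, we have $\|d\Phi_\sigma-1\|\le\frac12$ on a ball of fixed radius, provided $\delta_0$ is small. Moreover $|\Phi_\sigma(0)|\le C\delta$. For small $\delta_0$ the contraction principle gives a unique zero $t_\sigma$ in this ball. It is continuous in $\sigma$, and $|t_\sigma|\le2|\Phi_\sigma(0)|$. Take $g'_\sigma=g_\sigma+R_\sigma t_\sigma$. Transversality holds because $d\Phi_\sigma$ is invertible.
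\end{proof}

\subsection{Dimension four}
For $n=4$, the cotangent space of $\cS$ at $\Pi(g)$ is $\cH^+\otimes\cH^-$, where $\cH^\pm$ are the spaces of self-dual and anti-self-dual harmonic forms. The rank one case of the next lemma is the usual transversality statement \cite{donaldson,dk}.

\begin{lemma}\label{rank}
No non-zero tensor of rank at most three in $\cH^+\otimes\cH^-$ annihilates the image of $d\Pi_g$.
\end{lemma}

\begin{proof}
Let $\sum_{i=1}^ru_i\otimes v_i$ annihilate the image, where $r\ge1$ and each of the families $u_i$ and $v_i$ is linearly independent. Trace-free variations of the metric correspond to sections of $\Lambda^+\otimes\Lambda^-$. So Lemma \ref{variation} gives $\sum u_i(x)\otimes v_i(x)=0$ at every point, and hence
\[
\dim\operatorname{span}\{u_i(x)\}+\dim\operatorname{span}\{v_i(x)\}\le r .
\]
By unique continuation \cite{aronszajn}, a non-zero harmonic form is non-zero on an open dense set. Thus $r\ge2$.

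Suppose $u_2=fu_1$ on a ball where $u_1\ne0$. Then $df\wedge u_1=0$, so $f$ is constant, because $u_1$ is non-degenerate. Unique continuation now contradicts independence. Hence the first dimension is at least two on an open dense set. The same holds for the second, and $r\ge4$.
\end{proof}

\begin{remark}\label{critical}
A product metric on a product of two closed Riemann surfaces of genus at least two is critical. Indeed, let $a_1,a_2$ be independent holomorphic $1$-forms on the first factor, and $c$ a non-zero one on the second. The tensor $(a_1\wedge c)\otimes(a_2\wedge\bar c)-(a_2\wedge c)\otimes(a_1\wedge\bar c)$ is non-zero, but vanishes pointwise.
\end{remark}

\section{Degenerate metrics and constant forms}

We use two facts repeatedly. A piecewise smooth form is closed as a current if its pieces are closed and have equal pull-backs to common faces. A closed $L^2$ form of degree $m$ with compact support in a chart $\R^n\subset X$ belongs to $\cB$, since $H^m_c(\R^n)=0$.

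\subsection{Weak families}

\begin{definition}
A weak family over a compact polyhedron $P$ consists of frames $\omega_\sigma$ and measurable fields $\gamma_\sigma$ of non-negative quadratic forms on $TX$, for $\sigma\in P$, with the following properties.

$(1)$ $\gamma_\sigma=g_0$ outside a fixed compact set $K$, $\gamma_\sigma\le Cg_0$, and $\sigma\mapsto\gamma_\sigma$ is continuous in measure.

$(2)$ On each compact set, $|\omega_\sigma(v_1,\dots,v_m)|\le C\prod_i\gamma_\sigma(v_i,v_i)^{1/2}$.

\noindent The constants are independent of $\sigma$. We define $I(\gamma_\sigma,\omega_\sigma)$ by integrating over the set where $\gamma_\sigma$ is positive definite.
\end{definition}

The frames are not required to be continuous in $\sigma$.

\begin{lemma}\label{smooth}
Given a weak family and $\epsilon>0$, there is a continuous $g:P\to\Met$ with
\[
|I(g_\sigma,\omega_\sigma)-I(\gamma_\sigma,\omega_\sigma)|<\epsilon .
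\]
If $\gamma$ restricts to a continuous map from a subpolyhedron $P_0$ to $\Met$, we can arrange the same estimate along the segments from $\gamma_\sigma$ to $g_\sigma$ for $\sigma\in P_0$.
\end{lemma}

\begin{proof}
Take a compactly supported cut-off function $\chi$ equal to $1$ near $K$, and put $\gamma^t=\gamma+t\chi g_0$. By $(2)$, the norm $|\omega|_{\gamma^t}$ is bounded on $\operatorname{supp}\chi$ independently of $t$ and $\sigma$. Let $0<\theta<1$. Where $\det_{g_0}\gamma<\theta$, the integrands of $I$ for $\gamma$ and for $\gamma^t$ are thus both $O(\sqrt{\theta+t})$. Where $\det_{g_0}\gamma\ge\theta$, the form $\gamma$ is uniformly positive, and the integrands converge uniformly as $t\to0$. So $I(\gamma^t,\omega)\to I(\gamma,\omega)$ uniformly in $\sigma$.

Fix a small $t$. Let $M$ be a smoothing operator near $\operatorname{supp}\chi$, built from a partition of unity and convolutions with positive kernels. Put $g=\chi M\gamma^t+(1-\chi)\gamma^t$. This is a continuous family of smooth metrics, with upper and lower bounds independent of the smoothing radius. As this radius tends to zero, $g-\gamma^t\to0$ in $L^1$, uniformly on the compact family. The frames are uniformly bounded on $\operatorname{supp}\chi$, so the first assertion follows. Over $P_0$ both approximations converge in $C^0$, which gives the second.
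\end{proof}

\subsection{Exchange of constant forms}
Let $A$ be a finite-dimensional vector space over $\Q$. Let $L=L(A)$ be the $\Delta$-complex whose $k$-simplices are the constant $m$-forms on the standard $k$-simplex with coefficients in $A$. The faces are given by restriction. Such forms correspond to $A$-valued simplicial $m$-cocycles. So $L$ is the standard model of $K(A,m)$ \cite{em}, realised without collapsing degenerate simplices. It has a single vertex.

The complex $L$ carries a tautological closed $m$-form $\Omega$, which represents the fundamental class. Let $g_L$ be the metric which makes every simplex regular with unit edges, and let $L'$ be the $(n-1)$-skeleton. A linear map of coefficient spaces induces a simplicial map which is compatible with $\Omega$ and preserves $g_L$.

The reduced integral homology of $K(A,m)$ is a rational vector space, and its rational cohomology is the free graded commutative algebra on $A^*$ in degree $m$ \cite{fht}. By the simplicial de Rham theorem \cite{dupont},
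\begin{equation}\label{inj}
H_n(L;\Z)\to A\otimes A,\quad z\mapsto\int_z\Omega\wedge\Omega,\qquad\text{is injective.}
\end{equation}

A \emph{cube} will mean a translate of $[0,r]^n$ in $\R^n$ with $r$ rational. Divide it in the standard way into $n!$ ordered simplices. A constant $m$-form $\xi$ with coefficients in $A$ defines a simplicial map $j_\xi$ from the cube to $L$, with $j_\xi^*\Omega=\xi$. This map agrees on opposite faces, so it defines an $n$-cycle in $L$.

Let $B\subset\R^n$ be a PL ball, let $C_\nu$ be finitely many disjoint cubes in its interior, and put $D=B\setminus\bigcup\mathring C_\nu$. For a collection $\xi=(\xi_\nu)$ of constant forms on these cubes, put
\[
q(\xi)=\sum_\nu\int_{C_\nu}\xi_\nu\wedge\xi_\nu\in A\otimes A .
\]
A \emph{realisation} of $\xi$ is a PL map $f:B\to L$ with $f|C_\nu=j_{\xi_\nu}$ and $f(D)\subset L'$. The tensor $f^*g_L$ is then degenerate on $D$.

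\begin{lemma}\label{exchange}
Let $f$ realise $\xi$. Let $\xi'$ be another collection, possibly on other cubes in $B$, with $q(\xi')=q(\xi)$.

$(1)$ There is a realisation $f'$ of $\xi'$ with $f'=f$ on $\partial B$.

$(2)$ Suppose in addition that $A=A_0\oplus A_1$, that $f$ takes values in $L(A_0)$, and that $\xi'=(\xi,\eta)$ on the same cubes. Let $p:L(A)\to L(A_0)$ be the projection. Then $f'$ can be chosen so that $pf'|D$ is PL homotopic to $f|D$ in $L(A_0)'$, relative to $\partial D$.
\end{lemma}

\begin{proof}
Since $m\ge2$, the complex $L'$ is simply connected, and $\pi_n(L,L')\cong H_n(L,L')$ by the Hurewicz theorem. So \eqref{inj} gives
\[
\sum[j_{\xi_\nu}]=\sum[j_{\xi'_\nu}]\quad\text{in }\pi_n(L,L').
\]
The boundaries of these sums agree in $\pi_{n-1}(L')$.

A ball with holes is obtained from its boundary by attaching arcs and a single $n$-cell. A map from its boundary to a simply connected space extends exactly when the class of the outer sphere is the sum of the classes of the inner spheres. This holds for $f|\partial B$ and $\xi$, and hence also for $f|\partial B$ and $\xi'$. This proves $(1)$.

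By the same cell structure, two extensions of one map $\partial D\to L(A_0)'$ become homotopic relative to $\partial D$ after one of them is altered on a small ball by an element of $\pi_n(L(A_0)')$. Since $p$ retracts $L(A)'$ onto $L(A_0)'$, we can alter $pf'$ in this way by altering $f'$. This proves $(2)$.

All maps and homotopies have image in finite subcomplexes, and can be made PL by relative simplicial approximation.
\end{proof}

\subsection{Coloured cubes}
Put $dx'=dx_1\wedge\dots\wedge dx_m$ and $dx''=dx_{m+1}\wedge\dots\wedge dx_n$. For column vectors $y,z\in\R^a$, consider the form
\[
\xi(y,z)=r^{-m}(y\,dx'+z\,dx'')
\]
on a cube of side $r$. Its Euclidean energy is $yy^t+zz^t$, and the integral of its square is $yz^t+(-1)^mzy^t$.

Call a matrix $e$ \emph{admissible} if it is rational and $e^t=(-1)^me$. Any admissible $a\times a$ matrix can be written as
\begin{equation}\label{fix}
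e=\sum_{\mu=1}^a\bigl(y_\mu z_\mu^t+(-1)^mz_\mu y_\mu^t\bigr),\qquad |y_\mu|,|z_\mu|=O(|e|^{1/2}),
\end{equation}
with rational vectors. To see this, take a rational $s$ comparable to $|e|^{1/2}$. Let $y_\mu$ be $s$ times the $\mu$-th unit vector, and let $z_\mu^t$ be the $\mu$-th row of $e/2s$.

\begin{lemma}\label{cubes}
Let $\omega\in Z^a$ be smooth, let $\mathcal F$ be a compact set of $L^1$ densities on $X$, and let $N\ge1$ and $\delta>0$. Let $q_0$ be an admissible matrix sufficiently close to $\frac1N\int_X\omega\wedge\omega$. Then there are an oriented chart $\R^n\subset X$, a smooth $\omega'\in Z^a$, and finitely many disjoint cubes in the chart with colours $c=1,\dots,N$, such that the following hold. Here $U_c$ is the union of the cubes of colour $c$.

$(1)$ $\omega'-\omega$ has compact support in the chart, and $\|\omega'-\omega\|_{L^2}<\delta$.

$(2)$ $\omega'$ is constant and rational on each cube, and $\int_{U_c}\omega'\wedge\omega'=q_0$ for all $c$.

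$(3)$ $|\int_{U_c}\varphi-\frac1N\int_X\varphi|<\delta$ for all $c$ and all $\varphi\in\mathcal F$.
\end{lemma}

\begin{proof}
{\bf Step 1:}
Add the entries of $\omega\wedge\omega$ to $\mathcal F$. Let $\delta'$ be small in terms of $\delta,n,a,N$ and $\|\omega\|$, and assume $|q_0-\frac1N\int\omega\wedge\omega|<\delta'$. Choose finitely many disjoint smooth closed balls, outside which every $\varphi\in\mathcal F$ has norm less than $\delta'$. As $X$ is connected, they lie in one oriented chart $\R^n$. We may assume that $g_0$ is Euclidean at the origin, and that the balls lie in $[-R,R]^n$ for an integer $R$.

Divide $[-R,R]^n$ into cells of side $l^{-2}$. In each cell take the concentric cube of side $l^{-2}-l^{-3}$, and colour it by the first index of the cell modulo $N$. As $l\to\infty$, the indicator function of $U_c$ converges weakly to $1/N$ on $[-R,R]^n$. So $(3)$ holds with error $2\delta'$ for large $l$.

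On each cell write $\omega=\xi+d\beta$, where $\xi$ is constant and rational, $d\beta=O(l^{-2})$ and $\beta=O(l^{-4})$. Subtract $d(\chi\beta)$, where $\chi$ is supported in the open cell, equals $1$ on the cube, and has $d\chi=O(l^3)$. The result $\omega'$ is constant and rational on the cubes, and $\omega'-\omega=O(l^{-1})$ uniformly. We take $l$ so large that $\|\omega'-\omega\|_{L^2}<\delta'$.

{\bf Step 2:}
The matrices $e_c=q_0-\int_{U_c}\omega'\wedge\omega'$ are admissible and of size $O(\delta')$. The origin lies in no cube. By cutting off a radial primitive, we make $\omega'$ vanish on a very small ball about the origin, at arbitrarily small cost in $L^2$.

In this ball place $a$ new cubes of each colour, with disjoint doubles. Decompose each $e_c$ as in \eqref{fix}. Add to $\omega'$ exact forms which are supported in the doubles and equal $\xi(y_\mu,z_\mu)$ on the new cubes. Then $(2)$ holds exactly. The $L^2$ norm of $m$-forms is scale invariant, so the added forms have norm $O(\sqrt{\delta'})$, however small the ball is. This gives $(1)$, and $(3)$ persists if the ball is small enough.
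\end{proof}

\section{Deformation process}

\subsection{Preparation}\label{prep}
Take $\omega'$ and the cubes $C_\nu$ from Lemma \ref{cubes}, and put $U=\bigcup C_\nu$ and $\xi_\nu=\omega'|C_\nu$. We open up a degenerate region around the cubes, using standard PL topology \cite{rs}.

Join the cubes in a chain by disjoint PL arcs with end points at corners. This gives a collapsible polyhedron $\Gamma$. Triangulate the chart so that the cubes and arcs are subcomplexes and $\Gamma$ is full. The derived neighbourhood $B$ of $\Gamma$ is a PL ball. Put $D=B\setminus\mathring U$.

Define a map $\pi$, linear on the simplices of the barycentric subdivision, as follows. If a simplex meets $\Gamma$, send its barycentre to the barycentre of its intersection with $\Gamma$. Fix all other barycentres. Put
\[
\pi_\tau=(1-\tau)\,\mathrm{id}+\tau\pi,\qquad 0\le\tau\le1 .
\]
These maps are the identity on $\Gamma$ and outside a compact part of the chart, so they extend to $X$. For $\tau<1$, the map $\pi_\tau$ carries one derived subdivision to another, and is an orientation-preserving homeomorphism. Hence, for a smooth metric $g$ and a smooth frame $\zeta$,
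\begin{equation}\label{invariant}
I(\pi_\tau^*g,\pi_\tau^*\zeta)=I(g,\zeta).
\end{equation}
This holds also at $\tau=1$, since the integrand is the original one at $\pi_\tau(x)$, multiplied by $\det d\pi_\tau$.

The map $\pi$ sends $D$ into the $(n-1)$-dimensional set $\Gamma\setminus\mathring U$. So $D$ contributes nothing at $\tau=1$, and
\begin{equation}\label{outside}
I_{X\setminus B}(\pi^*g,\pi^*\zeta)=I_{X\setminus U}(g,\zeta).
\end{equation}
Let $j:\Gamma\to L(\Q^a)$ be $j_{\xi_\nu}$ on $C_\nu$ and constant on the arcs. Then
\begin{equation}\label{realise}
f=j\circ\pi|B\ \text{ realises }\xi,\qquad f^*\Omega=\pi^*\omega'\ \text{ on }B .
\end{equation}

\begin{lemma}\label{exist}
Every $G\in\cS$ is the period of a regular metric.
\end{lemma}

\begin{proof}
Use a $G$-orthonormal basis. Choose finitely many $y_\nu\in\R^b$ such that the matrices $y_\nu y_\nu^t$ span $\Sym$ and have sum $\frac12G$. For this, start with a spanning set of small ones, and write the remainder as a sum of squares. Put $z_\nu=Jy_\nu$. The forms $\xi(y_\nu,z_\nu)$ on Euclidean cubes have total energy $G$, and the integrals of their squares add up to
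\[
\tfrac12\bigl(J^t+(-1)^mJ\bigr)=Q .
\]

Let $T\in T_G\cS$, so that $z_\nu^tTz_\nu=-y_\nu^tTy_\nu$. For $k=dx_1^2+\dots+dx_m^2$, the integral of $\langle S_T,k\rangle$ over the $\nu$-th cube is
\[
\tfrac m2\,(z_\nu^tTz_\nu-y_\nu^tTy_\nu)=-m\,y_\nu^tTy_\nu .
\]
So the cubes contribute at least $\sum_\nu|y_\nu^tTy_\nu|$ to $\kappa(T)$. This sum is bounded below on $\mathbb S$ by some $2\kappa_0>0$.

Apply Lemma \ref{cubes} to $\omega=\omega^{g_0}$, with $N=1$, $\mathcal F=\{|\omega|^2\vol\}$ and $\delta\to0$, taking $q_0\to Q$. Let $f$ be as in \eqref{realise}. Approximate $y_\nu,z_\nu$ by rational vectors, and add $b$ small pairs from \eqref{fix}. This gives a collection $\xi'$ on new cubes in $B$ with $q(\xi')=q_0=q(\xi)$. Let $f'$ be its realisation from Lemma \ref{exchange}$(1)$.

Consider the frame which is $f'^*\Omega$ on $B$ and $\pi^*\omega'$ outside $B$. Let $\gamma$ be Euclidean on the new cubes, $f'^*g_L$ on the rest of $B$, and $\pi^*g_0$ outside $B$. This is a weak family over a point. By \eqref{outside}, it has $E=G+o(1)$, and $\kappa\ge2\kappa_0-o(1)$ on $T_G\cS\cap\mathbb S$. Now apply Lemmas \ref{smooth}, \ref{near} and \ref{correct}, with $\Sigma=\{G\}$.
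\end{proof}

\subsection{Contraction of spheres}
The next proposition is the main step. For $\cC\subset\Sym\times C(\mathbb S)$, let $\Met(\cC)$ be the set of metrics $g$ which have some frame $\omega$ with $I(g,\omega)\in\cC$.

\begin{prop}\label{contract}
Let $\cC$ be open and convex, and let $k\ge0$. Suppose $g:S^k\to\Met$ is continuous and $I(g_s,\omega^{g_s})\in\cC$ for all $s$. Then $g$ is null-homotopic in $\Met(\cC)$.
\end{prop}

\begin{proof}
{\bf Step 1:}
The harmonic frames are continuous in $L^2$. A fine partition of unity $\lambda_1,\dots,\lambda_l$ on $S^k$ therefore gives smooth frames $\omega^1,\dots,\omega^l$ such that
\[
I(s):=I(g_s,\omega_s)\in\cC,\qquad \omega_s=\sum_i\lambda_i(s)\omega^i .
\]
Extend $g$ and $\lambda$ over the disc $P=D^{k+1}$ by coning, keeping $\sum\lambda_i=1$. This extends $I(s)$ continuously to $P$, where it may leave $\cC$.

Let $\mathcal K$ be the convex hull of $I(S^k)$. By compactness of $S^k$ and convexity of $\cC$, some $3\epsilon$-neighbourhood of $\mathcal K$ lies in $\cC$. Fix $N$ with
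\[
\operatorname{diam}I(P)<N\epsilon .
\]
By Lemma \ref{smooth}, it suffices to contract $g|S^k$ through a weak family on which $I$ stays within $2\epsilon$ of $\mathcal K$.

{\bf Step 2:}
Apply Lemma \ref{cubes} to $\omega=(\omega^1,\dots,\omega^l)$. For $\mathcal F$ take the integrands of $E(g_s,\omega_s)$ and of $\kappa(g_s,\omega_s)(T)$, for all $s\in P$ and $T\in\mathbb S$. We have $\int_X\omega^i\wedge\omega^j=Q$ for all $i,j$. So we may choose $q_0$ with all its blocks equal to one admissible matrix $Q'$, and then
\begin{equation}\label{blocks}
\int_{U_c}\omega'^i\wedge\omega'^j=Q'\qquad\text{for all }c,i,j .
\end{equation}
Put $\omega'_s=\sum\lambda_i(s)\omega'^i$. If $\delta$ is small, then \eqref{lip} and Lemma \ref{cubes} give
\begin{equation}\label{average}
\Bigl|I_{X\setminus U}(g_{s_0},\omega'_{s_0})+\sum_{c=1}^NI_{U_c}(g_{s_c},\omega'_{s_c})-\frac1N\sum_{c=1}^NI(s_c)\Bigr|<\epsilon
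\end{equation}
for all $s_0,\dots,s_N\in P$. In particular $|I(g_s,\omega'_s)-I(s)|<\epsilon$.

{\bf Step 3:}
We make the colours independent. Take $B,D,\pi$ and $f$ from subsection \ref{prep}. The collection $\xi=(\xi^1,\dots,\xi^l)$ has coefficients in $A_0=(\Q^b)^l$. Define $\eta=(\eta^{c,i})$, with coefficients in $A_1=(\Q^b)^{Nl}$, by
\[
\eta^{c,i}=\begin{cases}\xi^i-\xi^1&\text{on the cubes of colour }c,\\ 0&\text{on the other cubes.}\end{cases}
\]
By \eqref{blocks},
\[
\int_U\eta^{c,i}\wedge\xi^j=0,\qquad\int_U\eta^{c,i}\wedge\eta^{c',j}=0 .
\]
Hence $q(\xi,\eta)=q(\xi,0)$. Let $f'$ be the realisation of $(\xi,\eta)$ given by Lemma \ref{exchange}$(2)$.

Write $f'^*\Omega=(\tilde\omega^i,\tilde\eta^{c,i})$ on $B$, and extend these forms by $(\pi^*\omega'^i,0)$ outside $B$. They are closed because $f'=f$ on $\partial B$. Each $\tilde\omega^i$ is a frame, and the components of $\tilde\eta^{c,i}$ lie in $\cB$.

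For $\mathbf s=(s_0,\dots,s_N)\in P^{N+1}$, put
\[
\omega_{\mathbf s}=\sum_i\lambda_i(s_0)\tilde\omega^i+\sum_{c,i}\bigl(\lambda_i(s_c)-\lambda_i(s_0)\bigr)\tilde\eta^{c,i},
\]
\[
\gamma_{\mathbf s}=\begin{cases}g_{s_c}&\text{on }U_c,\\ f'^*g_L&\text{on }D,\\ \pi^*g_{s_0}&\text{on }X\setminus B.\end{cases}
\]
This is a weak family. Since $\sum\lambda_i=1$, the frame $\omega_{\mathbf s}$ equals $\omega'_{s_c}$ on $U_c$, and it equals $\pi^*\omega'_{s_0}$ outside $B$. The region $D$ contributes nothing to $I$. By \eqref{outside} and \eqref{average},
\begin{equation}\label{mean}
\Bigl|I(\gamma_{\mathbf s},\omega_{\mathbf s})-\frac1N\sum_{c=1}^NI(s_c)\Bigr|<\epsilon .
\end{equation}

{\bf Step 4:}
We join the family $(g_s,\omega'_s)$, $s\in S^k$, to the diagonal family $\mathbf s=(s,\dots,s)$ in three moves, none of which changes $I$.

First pull back by $\pi_\tau$ for $0\le\tau\le1$, and use \eqref{invariant}.

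Next keep the frame fixed, and change the tensor on $D$ linearly from $\pi^*g_s$ to $f^*g_L$. Both tensors vanish on $\ker d\pi\ne0$, so all the intermediate ones are degenerate. Both bound the frame, by \eqref{realise}, so the intermediate ones bound it uniformly.

Finally let $f_\tau:D\to L(A_0)'$ be the homotopy from $f$ to $pf'$. On $D$ use the tensor $f_\tau^*g_L$ and the form $\sum\lambda_i(s)f_\tau^*\Omega^i$, where $\Omega^i$ are the $l$ components of $\Omega$. The tensor is degenerate, and it is continuous in measure because the homotopy is PL. The form fits into a frame on $X$ because $f_\tau$ is fixed on $\partial D$. Since $p^*g_L=g_L$, we end at the diagonal family.

{\bf Step 5:}
Fix a base point of $S^k$. Starting from $(s,\dots,s)$, move the coordinates $s_0,s_1,\dots,s_N$ to the base point one after another, along straight segments in $P$. The final pair does not depend on $s$.

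At each moment at most one coordinate lies outside $S^k$. So the mean in \eqref{mean} is within $\operatorname{diam}I(P)/N<\epsilon$ of $\mathcal K$, and $I$ stays within $2\epsilon$ of $\mathcal K$. Together with Step 4, this is the contraction required in Step 1.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
{\bf Step 1:}
Let $P$ be a closed disc, possibly a point. Let $g:\partial P\to\Met_\Sigma$ and $G:P\to\Sigma$ be continuous, with $\Pi g=G$ on $\partial P$. For $(1)$, it suffices to extend $g$ to a map $P\to\Met_\Sigma$ with $\Pi g$ arbitrarily close to $G$. Indeed, these two maps to $\Sigma$ are then homotopic relative to $\partial P$.

By Lemma \ref{exist} and the implicit function theorem on finite-dimensional slices, $\Pi$ has local sections through regular metrics near every point of $\cS$. By compactness there is $\kappa_0>0$ such that each $G_\sigma$ is the period of a metric $g'$ with $\kappa_{g'}\ge2\kappa_0$ on $\nu_{G_\sigma}\cap\mathbb S$. We take $\kappa_0$ so small that the given metrics over $\partial P$ satisfy this bound too.

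Triangulate $P$, and choose such metrics at the interior vertices. Write $o(1)$ for quantities which tend to zero with the mesh, uniformly in $\sigma$. We extend $g$ over successive skeleta so that
\begin{equation}\label{good}
\Pi(g_\sigma)=G_\sigma+o(1),\qquad \kappa_{g_\sigma}\ge2\kappa_0-o(1)\ \text{ on }\nu_{G_\sigma}\cap\mathbb S .
\end{equation}

Suppose this has been done on the boundary of a simplex, and let $v$ be one of its vertices. The seminorms $\kappa_{g_\sigma}$ are bounded by $C|\Pi(g_\sigma)|$, so they are uniformly Lipschitz. Hence, for some $\epsilon=o(1)$, the values $(\Pi(g_\sigma),\kappa_{g_\sigma})$ on this boundary lie in the open convex set
\[
\cC=\{(E,\kappa):\ E<(1+\epsilon)G_v,\ \ \kappa>2\kappa_0-\epsilon\ \text{ on }\nu_{G_v}\cap\mathbb S\}.
\]
Proposition \ref{contract} extends $g$ over the simplex with values in $\Met(\cC)$. By Lemma \ref{near}, the extension satisfies \eqref{good} again.

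There are only $\dim P$ stages, so \eqref{good} holds on all of $P$. For a small mesh, Lemma \ref{correct} moves the family into $\Met_\Sigma$ without changing it on $\partial P$. This proves $(1)$.

{\bf Step 2:}
Taking $\Sigma$ to be a point shows that the fibres of $\Pi|\Met^{\rm reg}$ are weakly contractible. Given a compact family of regular metrics, choose approximate right inverses $R_\sigma$ as in Lemma \ref{correct}. The contraction principle then lifts any homotopy of their periods for a short time. Thus $\Pi|\Met^{\rm reg}$ is a Serre microfibration. A Serre microfibration with weakly contractible fibres is a Serre fibration \cite[Lemma 2.2]{weiss}.

For density, let $g\in\Met$. Choose a regular $g_1$, and a finite-dimensional space of tensors which $d\Pi_{g_1}$ maps isomorphically onto the tangent space of $\cS$. The Gram determinant of $d\Pi_{g+t(g_1-g)}$ on this space is analytic in $t\in[0,1]$ and non-zero at $t=1$. So it is non-zero for small $t>0$. This proves $(2)$. \qed

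\begin{proof}[Proof of Corollary \ref{four}]
Transversality to an open set is vacuous, which gives $(1)$.

For $(2)$, let $\Sigma$ consist of the periods for which $V$ is self-dual, or anti-self-dual respectively. It is the Grassmannian of maximal positive subspaces of $V^\perp$, and so it is contractible. Its conormal space is $V\otimes\cH^-$ or $\cH^+\otimes V$. By Lemma \ref{rank}, $\Met_\Sigma=\Pi^{-1}(\Sigma)$.

Under the hypothesis of $(3)$, the same lemma shows that all metrics are regular.

For $(4)$, note that $\Pi:\Met^{\rm reg}\to\cS$ is equivariant under orientation-preserving diffeomorphisms. The induced map of associated bundles is therefore a Serre fibration with weakly contractible fibres, and sections over a CW complex lift.
\end{proof}

\section{Open manifolds}

\subsection{Proof of Theorem \ref{open}}
{\bf Step 1:}
Take an exhaustion $K_1\Subset K_2\Subset\cdots$ of $X$ by compact smooth domains. Put $Y_j=\partial K_j$ and $W_j=K_j\setminus\mathring K_{j-1}$, where $K_0=\emptyset$. Choose disjoint collars $Y_j\times[-2,2]$, and a metric $h$ which is a product on them.

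Cut along each $Y_j$ and insert a cylinder $N_j=Y_j\times[0,T_j]$, with $T_j\ge2$ to be chosen. We obtain a Riemannian manifold $(\hat X,\hat h)$ diffeomorphic to $X$. Choose a smooth positive function $\rho$ with $\rho\le T_j^{-1}$ on $W_j\cup N_j$, and with equality on the middle half of $N_j$. Put
\[
g_0=\rho^2\hat h .
\]
A divergent path crosses all but finitely many $N_j$, and each crossing has length at least $\frac12$. So $g_0$ is complete. In degree $m$, the metrics $g_0$ and $\hat h$ have the same $L^2$ norm and the same Hodge star.

{\bf Step 2:}
We arrange that every smooth closed $L^2$ form $u$ of degree $m$ has its class in $\hat H$. Let $\mathcal N\subset H_m(X;\R)$ be the annihilator of $\hat H$. Since $\dim\hat H<\infty$, the annihilator of $\mathcal N$ is $\hat H$. Choose a sequence $z_i$ spanning $\mathcal N$, with $z_i$ carried by $K_i$.

For $j\ge i$, the cycle $z_i$ pairs trivially with $H^m(K_j,Y_j)$, so it is homologous to a cycle in $Y_j$. Let $\zeta_{ij}$ be a closed form on $Y_j$ dual to this cycle. Averaging over the slices of $N_j$ gives
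\[
|\langle u,z_i\rangle|\le T_j^{-1/2}\|\zeta_{ij}\|_{L^2(Y_j)}\|u\|_{L^2(N_j)} .
\]
We require $T_j\ge\max_{i\le j}\|\zeta_{ij}\|^2$. Letting $j\to\infty$, we get $\langle u,z_i\rangle=0$ for all $i$, as desired.

{\bf Step 3:}
Let $g\in\Met(\hat X,g_0)$ and $u\in\cH(\hat X,g)$. Below, $C_j$ denotes constants which depend on $j$ and on the choices made on $(X,h)$, but not on $u$, $g$ or any of the lengths $T_i$. The constant $c$ may depend on all of these, but not on $j$. Pointwise norms are taken with $\hat h$.

By Step 2, both $u$ and $*u$ are cohomologous to compactly supported forms. Choose a closed compactly supported $v$ such that $u-v$ is exact. For large $j$ we have $g=g_0$ and $v=0$ on $W_j$ and on the adjacent cylinders. Interior elliptic estimates then give $|u|\le cC_j$ on $W_j$.

For large $j$, both $u$ and $*u$ restrict to exact forms on the slices of $Y_j\times[-2,T_j+2]$. So both components of $u(t)$ are orthogonal to the harmonic forms of $Y_j$. Since $\partial_t^2u=\Delta_{Y_j}u$, the function $e(t)=\|u(t)\|^2_{L^2(Y_j)}$ satisfies
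\[
e''\ge2\lambda_je ,
\]
where $\lambda_j$ is the least positive eigenvalue of the Hodge Laplacian of $Y_j$. By the maximum principle, $e$ decays exponentially away from the two ends of the cylinder. Together with interior estimates this gives
\[
\int_{-1}^{T_j+1}\sup_{Y_j}|u(t)|\,dt\le cC_j .
\]

Take the coexact primitive of $u|Y_j\times0$, and add $\int_0^t\iota_{\partial_t}u$ to it. We obtain a form $\beta_j$ with
\[
d\beta_j=u-v,\qquad|\beta_j|\le cC_j\qquad\text{on }Y_j\times[-1,T_j+1].
\]
For the finitely many remaining $j$, take any primitive of $u-v$ there, and enlarge $c$.

{\bf Step 4:}
Let $\chi_j$ be a cut-off function supported in $Y_j\times(-1,T_j+1)$, equal to $1$ on $Y_j\times[-\frac12,T_j+\frac12]$, with $|d\chi_j|\le3$. The form
\[
\bar u=u-v-\sum_jd(\chi_j\beta_j)
\]
vanishes near the inserted cylinders. So it is a smooth exact form on the original manifold $X$, with $|\bar u|\le cC_j$ on $W_j$. By Lemma \ref{primitive}, it has a primitive $\bar\alpha$ with $|\bar\alpha|\le cC_j$ on $K_{j+1}$.

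Let $\psi:\hat X\to X$ be a smooth map with $|d\psi|\le2$ which compresses each $Y_j\times[-\frac12,T_j+\frac12]$ onto $Y_j\times[-\frac12,\frac12]$, and is the natural identification elsewhere. Put $\alpha=\psi^*\bar\alpha+\sum\chi_j\beta_j$. Then $d\alpha=u-v$, and $|\alpha|\le cC_j$ on $W_j\cup N_j$. Since $\alpha$ has degree $m-1$,
\[
\|\alpha\|^2_{L^2(g_0)}=\int\rho^2|\alpha|^2\vol_{\hat h}\le c^2\sum_j\frac{C_j^2(\vol W_j+\vol Y_j)}{T_j}.
\]
The numerators do not depend on $u$, $g$ or the lengths. Our last requirement on the $T_j$ is that this series converges. Then
\[
u=v+d\alpha,\qquad \operatorname{supp}v\ \text{compact},\qquad\alpha\in L^2,
\]
which proves $(2)$.

{\bf Step 5:}
By completeness, $d\alpha\in\cB$ whenever $\alpha$ and $d\alpha$ are in $L^2$. So the map $\cH(\hat X,g)\to\hat H$ preserves the intersection forms. If $u$ is exact, we may take $v=0$, and then $u\in\cH\cap\cB=0$. Finally, a closed compactly supported form differs from its harmonic projection by an $L^2$ limit of exact forms, so the two have the same de Rham class. This proves $(1)$. \qed

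\subsection{Proof of Corollary \ref{conj}}
Take $g_0$ from Theorem \ref{open}, so that $H\cong\hat H$. By Theorem \ref{main}, each maximal positive subspace of $\hat H$ is the space of self-dual $L^2$ harmonic forms of some $g\in\Met(X,g_0)$. All these forms are $L^2$ exact at infinity.

Conversely, let $g$ be any complete metric, and let $u\in\cH^+_e(X,g)$ equal $d\alpha$ near infinity, with $\alpha\in L^2$. Extend $\alpha$ over $X$ by a cut-off. Then $v=u-d\alpha$ has compact support and $d\alpha\in\cB$, so $\int v\wedge v=\|u\|^2$. Thus $\cH^+_e(X,g)$ maps injectively to a positive subspace of $\hat H$.

For $X_K$, the form on $\hat H$ is that of $\#^3(S^2\times S^2)$, whose positive index is three. \qed

\begin{remark}
The hypothesis in \cite{kato} which already detects the smooth structure is quasi-cylindricity. It requires an exhaustion by mutually diffeomorphic compact domains $K_i$, and Remark 1.4 of that paper leaves open whether $X_K$ has one. It does not, by a direct application of Taubes' theorem.

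Choose a compact set $C$ with $K_i\Subset C\Subset K_j$, whose complement in $X_K$ is a topological collar of the end. A diffeomorphism $K_j\to K_i$, or its square, is an orientation-preserving embedding $\phi$ with $\phi(C)\Subset C$. By van Kampen's theorem and a count of Betti numbers, the region between the spheres $\partial C$ and $\phi(\partial C)$ is a simply connected homology cobordism. Hence $K3\setminus\bigcap_k\phi^k(C)$ is simply connected and end-periodic, and is admissible in the sense of \cite{taubes}. Its intersection form is even and definite of rank $16$. By \cite[Theorem 1.4]{taubes}, a definite form of such a manifold is diagonalisable over $\Z$, a contradiction.
\end{remark}

\section{{\bf Appendix:} Primitives on open manifolds}

The following form of de Rham's theorem was used in Section 5.

\begin{lemma}\label{primitive}
On any Riemannian manifold there is a linear map $\mathcal P$, from smooth exact $m$-forms to smooth $(m-1)$-forms, with $d\mathcal Pu=u$ and the following property. For each compact $K$ there are a compact $K'$ and a constant $C$ with
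\[
\sup_K|\mathcal Pu|\le C\sup_{K'}|u| .
\]
\end{lemma}

\begin{proof}
Take a locally finite cover by small relatively compact convex balls, with a partition of unity $\rho_i$. On each non-empty intersection, the geodesic cone operator gives primitives and is bounded in the supremum norm. Descending the \v Cech--de Rham complex \cite{bt} with these operators, we write a closed form $u$ as the sum of a real \v Cech $m$-cocycle $c(u)$ and a total coboundary.

With suitable signs, the formula
\[
W\beta=\sum\pm\rho_{i_0}\,d\rho_{i_1}\wedge\dots\wedge d\rho_{i_p}\wedge\beta_{i_0\dots i_p}
\]
defines a chain map back to the de Rham complex, which is left inverse to restriction. Hence $u=Wc(u)+dAu$, where $c$ and $A$ are linear and satisfy local estimates of the stated kind.

On the finite chains of the nerve, choose a linear map $s:C_{m-1}\to C_m$ with $\partial s\partial=\partial$. If $u$ is exact, then $c(u)$ is a coboundary, and so it is the coboundary of $c(u)\circ s$. Each value of $c(u)\circ s$ involves finitely many values of $c(u)$. We put $\mathcal Pu=W(c(u)\circ s)+Au$.
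\end{proof}

\begin{thebibliography}{99}

\bibitem{aronszajn} N. Aronszajn, \emph{A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order}, J. Math. Pures Appl. 36 (1957), 235--249.

\bibitem{aps} M. F. Atiyah, V. K. Patodi and I. M. Singer, \emph{Spectral asymmetry and Riemannian geometry I}, Math. Proc. Cambridge Philos. Soc. 77 (1975), 43--69.

\bibitem{babenko} I. K. Babenko, \emph{Asymptotic invariants of smooth manifolds}, Russian Acad. Sci. Izv. Math. 41 (1993), 1--38.

\bibitem{bt} R. Bott and L. W. Tu, \emph{Differential forms in algebraic topology}, Springer, 1982.

\bibitem{donaldson} S. K. Donaldson, \emph{Connections, cohomology and the intersection forms of $4$-manifolds}, J. Differential Geom. 24 (1986), 275--341.

\bibitem{dk} S. K. Donaldson and P. B. Kronheimer, \emph{The geometry of four-manifolds}, Oxford University Press, 1990.

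\bibitem{dupont} J. L. Dupont, \emph{Curvature and characteristic classes}, Lecture Notes in Math. 640, Springer, 1978.

\bibitem{em} S. Eilenberg and S. Mac Lane, \emph{On the groups $H(\Pi,n)$, I}, Ann. of Math. 58 (1953), 55--106.

\bibitem{fht} Y. F\'elix, S. Halperin and J.-C. Thomas, \emph{Rational homotopy theory}, Springer, 2001.

\bibitem{gk} D. T. Gay and R. Kirby, \emph{Constructing symplectic forms on $4$-manifolds which vanish on circles}, Geom. Topol. 8 (2004), 743--777.

\bibitem{gromov} M. Gromov, \emph{Partial differential relations}, Springer, 1986.

\bibitem{kato} T. Kato, \emph{$L^2$ harmonic theory, Seiberg-Witten theory and asymptotics of differential forms}, arXiv:2001.02128.

\bibitem{katz} M. Katz, \emph{Four-manifold systoles and surjectivity of period map}, Comment. Math. Helv. 78 (2003), 772--786.

\bibitem{km} D. Kotschick and J. W. Morgan, \emph{$SO(3)$-invariants for $4$-manifolds with $b_2^+=1$, II}, J. Differential Geom. 39 (1994), 433--456.

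\bibitem{rs} C. P. Rourke and B. J. Sanderson, \emph{Introduction to piecewise-linear topology}, Springer, 1972.

\bibitem{scaduto} C. Scaduto, \emph{Metric stretching and the period map for smooth $4$-manifolds}, arXiv:2309.16820.

\bibitem{taubes} C. H. Taubes, \emph{Gauge theory on asymptotically periodic $4$-manifolds}, J. Differential Geom. 25 (1987), 363--430.

\bibitem{weiss} M. Weiss, \emph{What does the classifying space of a category classify?}, Homology Homotopy Appl. 7 (2005), 185--195.

\bibitem{white} B. White, \emph{Mappings that minimize area in their homotopy classes}, J. Differential Geom. 20 (1984), 433--446.

\end{thebibliography}

\end{document}
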